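# Local universality in the single ring theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X=U\Sigma V$, where $U,V$ are independent Haar unitary or Haar orthogonal matrices and $\Sigma$ is deterministic. We prove that the local eigenvalue statistics of $X$ converge to those of the Ginibre ensemble of the same symmetry class. In the bulk we assume only that the singular value distribution has a non-degenerate weak limit. At the edges we add a fourth moment condition. For real matrices the result includes points on the real axis. For complex matrices with bounded $\Sigma$ we also prove that the spectral radius has Gumbel fluctuations. The proofs rest on exact formulas that express eigenvalue correlations through the Cholesky pivots of $X^*X$.

## 1. Introduction

A random matrix is *isotropic* if its law is invariant under left and right multiplication by unitary matrices, or by orthogonal matrices in the real case. Akemann, Burda, Kieburg and Nagao [2] studied one solvable isotropic ensemble, the product of truncated unitary matrices, and found Ginibre statistics in the bulk and at the edge. We prove this for isotropic matrices with general singular values.

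### Previous results

The global eigenvalue distribution of $U\Sigma V$ is given by the single ring theorem. It was predicted by Feinberg and Zee [12], computed by Haagerup and Larsen [16], and proved by Guionnet, Krishnapur and Zeitouni [14]; see also Rudelson and Vershynin [26]. Convergence of the spectral radius was proved in [15, 5]. The finest general result is the local law of Bao, Erdős and Schnelli [4]. For bounded $\Sigma$, it gives the bulk density down to the scale $N^{-1/2+\varepsilon}$, just above the eigenvalue spacing.

To our knowledge, statistics on the scale of the spacing were known only for special isotropic ensembles, notably those with determinantal or Pfaffian structure [1, 2, 7, 18, 21]. In the complex case, Kieburg and Kösters [19] found the joint eigenvalue density for a general singular value density. Allard and Kieburg [3] derived finite-$N$ correlation functions involving one eigenvalue.

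For matrices with independent entries, local universality is known by work of Tao and Vu [27], Cipolloni, Erdős and Schröder [8], Maltsev and Osman [23], Dubova and Yang [10], and others. The Gumbel law is due to Rider [25] for Ginibre matrices and to Cipolloni, Erdős and Xu [9] for independent entries. These results do not cover $U\Sigma V$.

### Results

Let $\mathbb F=\mathbb R$ or $\mathbb C$, and let $\mathbb K_N=O(N)$ or $U(N)$ accordingly. Let $X=U\Sigma V$, with $U,V$ independent and Haar distributed on $\mathbb K_N$. Write $A=\Sigma^2=\operatorname{diag}(a_1,\dots,a_N)$, and let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $X$. Our standing assumption is that

$$\mu_N=\frac1N\sum_i\delta_{a_i}$$

converges weakly to a probability measure $\mu$ on $[0,\infty)$ that is not a point mass.

Put $r_+^2=\int a\,d\mu\in(0,\infty]$ and $r_-^2=(\int a^{-1}d\mu)^{-1}\in[0,\infty)$. For $\eta>0$ define

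$$\alpha(\eta)=\int\frac{\eta}{a+\eta}\,d\mu(a),\qquad \Psi(\alpha(\eta))=\eta\,\frac{1-\alpha(\eta)}{\alpha(\eta)} .$$

Both expressions have positive $\eta$-derivative, the second by Cauchy–Schwarz. Thus $\Psi$ is an increasing diffeomorphism from $(\mu\{0\},1)$ onto $(r_-^2,r_+^2)$. The single ring law gives mass $\Psi^{-1}(r^2)$ to the disc of radius $r$ [16, 17]. Its density at radius $r$ is

$$\varrho(r)=\frac1{\pi\Psi'(\alpha_0)},\qquad \alpha_0=\Psi^{-1}(r^2).$$

We consider three regimes, each with a radius $r$ and a scale $\sigma\asymp N^{-1/2}$.

- **(B) Bulk.** Fix $r\in(r_-,r_+)$ and put $\sigma^{-2}=\pi N\varrho(r)r^2$.
- **(E+) Outer edge.** Assume $\int a^2d\mu_N\to\int a^2d\mu<\infty$. Put $r^2=\int a\,d\mu_N$ and $N\sigma^2=r^{-4}\int a^2d\mu_N-1$.
- **(E−) Inner edge.** Assume $\int a^{-2}d\mu_N\to\int a^{-2}d\mu<\infty$. Put $r^{-2}=\int a^{-1}d\mu_N$ and $N\sigma^2=r^{4}\int a^{-2}d\mu_N-1$.

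Fix an angle $\vartheta$, put $z_0=re^{i\vartheta}$, and rescale the eigenvalues by

$$u_j=\sigma^{-1}(\lambda_j/z_0-1).$$

In case (E−), use $-u_j$ instead.

The *complex Ginibre bulk and edge processes* are the determinantal processes with kernels

$$\mathcal K(u,w)=\tfrac1\pi e^{u\bar w-|u|^2/2-|w|^2/2}\qquad\text{and}\qquad \mathcal K(u,w)\cdot\tfrac12\operatorname{erfc}\Big(\frac{u+\bar w}{\sqrt2}\Big).$$

The *real Ginibre bulk and edge processes* are the limits of $\sqrt N(\lambda_j-x)$ for a matrix with independent real $\mathcal N(0,1/N)$ entries, at $0<x<1$ and at $x=1$ respectively. Their Pfaffian correlation functions are computed in [7].

**Theorem 1.** *The point process $\sum_j\delta_{u_j}$ converges in law to the Ginibre bulk process in case (B), and to the Ginibre edge process in cases (E±). The limit is the real Ginibre process if $\mathbb F=\mathbb R$ and $z_0\in\mathbb R$, and the complex one otherwise. All correlation measures converge as well: for every $k$ and every $F\in C_c(\mathbb C^k)$,*

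$$\mathbb E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}F(u_{j_1},\dots,u_{j_k})$$

*converges to the corresponding expectation for the limit.*

In the bulk there is no assumption on $\|\Sigma\|$, on $\|\Sigma^{-1}\|$, on the regularity of $\mu$, or on the rate of convergence of $\mu_N$.

**Theorem 2.** *Let $\mathbb F=\mathbb C$ and $\sup_N\|\Sigma\|<\infty$. Take $r,\sigma$ as in (E+), and put $\gamma=\log\frac{\sigma^{-2}}{2\pi}-2\log\log\sigma^{-2}$. Then for every $x\in\mathbb R$,*

$$\mathbb P\Big(\max_j|\lambda_j|\le r\Big[1+\frac\sigma2\Big(\sqrt\gamma+\frac x{\sqrt\gamma}\Big)\Big]\Big)\longrightarrow e^{-e^{-x}} .$$

**Corollary 3.** *The bulk convergence in law holds for every isotropic ensemble whose squared singular value distribution converges in probability to a deterministic $\mu$ that is not a point mass.*

To deduce this, pass to almost surely convergent subsequences and condition on the singular values. Subject to the non-degeneracy of $\mu$, the corollary covers:

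- the Feinberg–Zee ensembles $e^{-N\operatorname{Tr}Q(X^*X)}dX$, for any nonconstant polynomial $Q$ with positive leading coefficient;
- products of a fixed number of independent, bounded isotropic matrices with convergent singular value distributions;
- the eigenvalues of $UY$, for any $Y$ independent of $U$ with a convergent singular value distribution.

We do not treat the origin, where different ensembles have different limits [1, 2], or the spectral radius of real matrices.

**Method.** Section 2 writes $k$-point correlations as sums of expectations, each involving only $k$ Cholesky pivots of $X^*X$. Section 3 shows that the pivots have asymptotically independent Gaussian fluctuations about a linear drift. The sums are then Riemann sums, which we evaluate in Section 4. On the real axis the formula gives only signed correlations, and Section 5 removes the signs. Section 6 proves Theorem 2.

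**Two reductions.** Case (E−) follows from (E+) applied to $X^{-1}$, since inversion acts on the local coordinate by $u\mapsto-u/(1+\sigma u)$. So we treat only (B) and (E+).

For fixed $N$, expectations of bounded continuous functions of the rescaled eigenvalues are continuous in $\Sigma$. We may therefore perturb each $\Sigma$ by an arbitrarily small amount. In particular, we assume that $\Sigma$ is invertible and avoids the null set in Proposition 4 below.

Throughout, $\operatorname{tr}$ is the normalized trace, and $c,C$ are positive constants independent of $N$.

## 2. Exact formulas

Let $S_0=X^*X$, and let $S_m$ be the Schur complement of the leading $m\times m$ block of $S_0$. The *pivot*

$$d_m=d_m(X)=(S_m)_{11},\qquad 0\le m<N,$$

is the squared distance from column $m+1$ of $X$ to the span of the first $m$ columns.

Put $p=1$ if $\mathbb F=\mathbb C$ and $p=2$ if $\mathbb F=\mathbb R$. Let $P_m$ be the leading $p\times p$ block of $S_m$. Put

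$$B_m=O_mP_m^{1/2},$$

where the $O_m$ are Haar distributed on $\mathbb K_p$, independent of each other and of $X$. Let $\mathcal M_k$ be the set of integer vectors $\mathbf m=(m_1,\dots,m_k)$ with $m_1\ge0$, $m_{j+1}\ge m_j+p$ and $m_k\le N-p$.

In the real case, a *pair* consists of two real numbers or two complex conjugate numbers. Define

$$s(x)=(-1)^{\#\{\text{real eigenvalues of }X\text{ greater than }x\}}.$$

For a pair $\Pi$ of eigenvalues, put $\epsilon(\Pi)=1$ if it is non-real, and $\epsilon(\{x,y\})=-s(x)s(y)$ if it is real. Write $\operatorname{Res}(\Pi,\Pi')=\prod_{z\in\Pi,\,w\in\Pi'}(z-w)$. For matrices, $\operatorname{Res}$ is applied to their spectra.

**Proposition 4.** *For almost every $\Sigma$, the spectrum of $X$ is almost surely simple and the following identities hold. In both, $F$ is bounded and measurable, and vanishes unless all points lie in a compact subset of $\mathbb C\setminus\{0\}$.*

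*(a) If $\mathbb F=\mathbb C$, then*

$$\mathbb E\sum_{\mathrm{distinct}}F(\lambda_{j_1},\dots,\lambda_{j_k})=\sum_{\mathbf m\in\mathcal M_k}\mathbb E\,(FW_{\mathbf m})(B_{m_1},\dots,B_{m_k}),\tag{1}$$

*where $W_{\mathbf m}(z)=|\det(z_i^{\,m_i-m_j})_{i,j\le k}|^2$. Moreover, the multisets $\{|\lambda_j|^2\}$ and $\{d_m\}$ have the same law.*

*(b) Let $\mathbb F=\mathbb R$. Let $F$ be a function of $k$ pairs that vanishes unless each pair has positive product. Then*

$$\mathbb E\sum_{\Pi_1,\dots,\Pi_k}F(\Pi_1,\dots,\Pi_k)\prod_j\epsilon(\Pi_j)=\sum_{\mathbf m\in\mathcal M_k}\mathbb E\,(FW_{\mathbf m})(\operatorname{sp}B_{m_1},\dots,\operatorname{sp}B_{m_k}),\tag{2}$$

*where the left sum is over ordered tuples of disjoint pairs of eigenvalues. For $\Pi_j=\{z_{2j-1},z_{2j}\}$, the weight is*

$$W_{\mathbf m}=\chi\,\det\big(z_i^{1-m_j},\,z_i^{-m_j}\big)_{i\le2k,\ j\le k}\ \prod_{j=1}^k\frac{(z_{2j-1}z_{2j})^{m_j}}{z_{2j-1}-z_{2j}},\qquad \chi=\operatorname{sgn}\prod_{i<j\le k}\operatorname{Res}(\Pi_i,\Pi_j).$$

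The statement about moduli extends Kostlan's theorem [20]; it can also be read from the Harish transform formulas in [19]. The proof compares the Schur and QR decompositions, in the spirit of [19], and uses partial Schur decompositions, which go back to [11].

It suffices to prove the identities when $\Sigma$ is random and $X$ has a bounded isotropic density $f$, compactly supported in $GL_N(\mathbb F)$. Varying $f$, and letting $F$ run through a countable determining class, then gives them for almost every $\Sigma$.

Let $\beta=\dim_{\mathbb R}\mathbb F$. For $N=n_1+\dots+n_\ell$ and matrices $R_i$ of size $n_i$, define

$$g(R_1,\dots,R_\ell)=\frac{\operatorname{vol}\mathbb K_N}{\prod_i\operatorname{vol}\mathbb K_{n_i}}\int f(R).$$

Here $R$ is block upper triangular with diagonal blocks $R_i$, and the integral is over the blocks above the diagonal. Volumes refer to the metric $\frac12\operatorname{Tr}\Theta^*\Theta$ on the Lie algebra. By isotropy, $g$ depends only on the singular values of each $R_i$.

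**Lemma 5.**

1. *Let $F$ be a function of the spectra of the blocks. Summing over $X$-invariant flags of type $(n_1,\dots,n_\ell)$, with $F$ evaluated on the induced diagonal blocks,*
$$\mathbb E\sum_{\mathrm{flags}}F=\int F\,\prod_{i<j}|\operatorname{Res}(R_i,R_j)|^\beta\,g\ dR_1\cdots dR_\ell .$$
2. *Let $\mathcal P_i$ be the leading $n_i\times n_i$ block of $S_{n_1+\dots+n_{i-1}}$, and let $O_i\in\mathbb K_{n_i}$ be independent Haar matrices. Then $(O_i\mathcal P_i^{1/2})_i$ has density*
$$g\,\prod_i|\det R_i|^{\beta(n_{i+1}+\dots+n_\ell)}.$$
3. *The function $g$ is unchanged by permuting its arguments, including arguments of different sizes.*

*Proof.* Let $Q$ run through a local section of the flag manifold $\mathbb K_N/\prod\mathbb K_{n_i}$, and put $\Theta=Q^*dQ$. The blocks $\Theta_{ji}$ with $j>i$ give the volume form of this manifold. Its total volume is the constant in $g$.

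For (1), write $X=QRQ^*$, so that $Q^*dX\,Q=dR+[\Theta,R]$. The part below the block diagonal is a block triangular linear function of $(\Theta_{ji})_{j>i}$. Its diagonal maps are $\Theta_{ji}\mapsto\Theta_{ji}R_i-R_j\Theta_{ji}$, with Jacobians $|\operatorname{Res}(R_i,R_j)|^\beta$. The area formula gives (1).

For (2), write $X=QR$. Each invertible $X$ determines exactly one flag, and $R_i^*R_i=\mathcal P_i$. Now $Q^*dX=dR+\Theta R$, and the diagonal maps are $\Theta_{ji}\mapsto\Theta_{ji}R_i$. This gives the stated density. It is left invariant in each $R_i$, so the polar factors are independent Haar matrices.

For (3), consider adjacent blocks $R,R'$. Let $\tilde g$ be the function $g$ with these two blocks merged and the other arguments fixed. It depends only on singular values, so

$$\int\tilde g\begin{pmatrix}R&Z\\0&R'\end{pmatrix}dZ=\int\tilde g\begin{pmatrix}R'^*&Z^*\\0&R^*\end{pmatrix}dZ .$$

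Hence $g(\dots,R,R',\dots)=g(\dots,R'^*,R^*,\dots)=g(\dots,R',R,\dots)$. ∎

*Proof of Proposition 4.* Write the Vandermonde determinant in $N$ variables as $\Delta(w)=\det(w_i^{N-1-m})$, with columns $m=0,\dots,N-1$.

(a) Put $n=N-k$. Complete invariant flags correspond to orderings of the eigenvalues. By Lemma 5(1), the left side of (1) equals

$$\frac1{n!}\int F(z)\,|\Delta(z,y)|^2g(z,y)\,dz\,dy,\qquad z\in\mathbb C^k,\ y\in\mathbb C^n.$$

Expand $\Delta$ along its first $k$ rows and integrate over the phases of the $y_i$. Distinct monomials in $y$ are orthogonal and $g$ is symmetric, so we obtain

$$\sum_{\mathbf m}\int F(z)\,\big|\det(z_i^{N-1-m_j})\big|^2\prod_{i=1}^n|y_i|^{2(N-1-m_i')}\,g(z,y)\,dz\,dy,$$

where $m'_1<\dots<m'_n$ are the remaining columns. By Lemma 5(2) and (3), the $y$-integral is the density of $(B_{m_j})_j$ divided by $\prod_j|z_j|^{2(N-1-m_j)}$. This is (1).

Similarly, a symmetric function of all the moduli has the same integral against $|\Delta|^2g/N!$ as against $\prod_i|w_i|^{2(N-i)}g$. This proves the statement about moduli.

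(b) Put $n=N-2k$ and use flags of type $(2,\dots,2,n)$. They correspond to tuples of disjoint pairs. Call the last block $Y$ and its eigenvalues $y$.

The number $\epsilon(\Pi_j)$ is the sign of the resultant of $\Pi_j$ with all the other eigenvalues. Hence $\prod_j\epsilon(\Pi_j)=\operatorname{sgn}\prod_j\operatorname{Res}(R_j,Y)$. By Lemma 5(1), the left side of (2) is

$$\int F\,\chi\,\frac{\Delta(z,y)}{\Delta(y)\prod_j(z_{2j-1}-z_{2j})}\,g(R_1,\dots,R_k,Y)\,dR\,dY .$$

Expand $\Delta(z,y)$ along its first $2k$ rows. Let $J$ be a set of $2k$ columns, with complement $m'_1<\dots<m'_n$. Its contribution to $\Delta(z,y)/\Delta(y)$ is

$$\pm\det(z_i^{N-1-m})_{m\in J}\ \mathsf s_\kappa(Y).$$

Here $\mathsf s_\kappa$ is the Schur polynomial, and $\kappa_i=\#\{m\in J:m>m_i'\}$. Note that $\kappa_i+n-i=N-1-m_i'$.

We use the classical formula for zonal polynomials [22, §VII.3]:

$$\int_{O(n)}\mathsf s_\kappa(OY)\,dO=\begin{cases}\displaystyle\int_{O(n)}\prod_{i=1}^n d_{i-1}(YO)^{\kappa_i/2}\,dO&\text{if all }\kappa_i\text{ are even},\\[2mm]0&\text{otherwise.}\end{cases}$$

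All $\kappa_i$ are even exactly when $J=\bigcup_j\{m_j,m_j+1\}$ for some $\mathbf m\in\mathcal M_k$. The sign in the expansion is then $+$.

Since $g$ is isotropic in $Y$, the zonal formula and Lemma 5(2), applied in the variable $Y$, give

$$\int \mathsf s_\kappa(Y)\,g(R_1,\dots,R_k,Y)\,dY=\int_{\mathbb R^n}\prod_i|x_i|^{N-1-m_i'}\,g(R_1,\dots,R_k,x_1,\dots,x_n)\,dx .$$

By Lemma 5(3) we may move $R_j$ to the positions $m_j,m_j+1$. By Lemma 5(2), the right side is then the density of $(B_{m_j})_j$ divided by $\prod_j|\det R_j|^{N-2-m_j}$. Since $\det R_j=z_{2j-1}z_{2j}>0$, this gives (2). ∎

## 3. Fluctuations of the pivots

For $p=1$, let $G$ be a standard real Gaussian. For $p=2$, let $G$ be a real symmetric matrix with independent centred Gaussian entries, of variance $2$ on the diagonal and $1$ off it. In both cases $\operatorname{tr}G$ is standard Gaussian.

**Proposition 6.** *There are integers $m_*$, with $m_*=0$ in case (E+) and $m_*/N\to1-\alpha_0$ in case (B), such that the following hold with $t_m=\sigma(m-m_*)$.*

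**(T)** *For all $K,L>0$ there is $C$ such that*

$$\mathbb P\big(d_m\ge r^2(1-K\sigma)\big)\le Ce^{-L|t_m|}\quad(m\ge m_*),$$
$$\mathbb P\big(d_m\le r^2(1+K\sigma)\big)\le Ce^{-L|t_m|}\quad(m\le m_*).$$

**(C)** *Every subsequence has a further subsequence for which there is a real random variable $\Xi$, equal to $0$ in case (E+), with the following property. Whenever $\mathbf m\in\mathcal M_k$ and $t_{m_j}\to t_j$,*

$$\big(\sigma^{-1}(P_{m_j}/r^2-I)\big)_{j\le k}\ \Longrightarrow\ \big((\Xi-t_j)I+G_j\big)_{j\le k},$$

*where the $G_j$ are independent copies of $G$, independent of $\Xi$.*

### 3.1 One elimination step

Put $\tau_m=\operatorname{tr}S_m$ and $v_m=\operatorname{tr}S_m^2-\tau_m^2$. Let $\mathcal F_m$ be generated by the leading $m\times m$ block of $S_0$ and the spectra of $S_0,\dots,S_m$. We use four facts.

First, conjugating $S_0$ by $I_m\oplus Q$ shows that, given $\mathcal F_m$, the matrix $S_m$ is a Haar conjugate of a fixed matrix. Also $P_m$ is $\mathcal F_{m+p}$-measurable.

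Second, $S_{m+1}^{-1}$ is a corner of $S_m^{-1}$. So the spectra of $S_m$ and $S_{m+1}$ interlace.

Third, $d_m$ is stochastically decreasing in $m$. Indeed, the columns of $X$ are exchangeable, so $d_m$ has the law of the squared distance from the last column to the span of the first $m$.

Fourth, direct computation gives

$$\xi_m:=\operatorname{Tr}S_m-\operatorname{Tr}S_{m+1}=\frac{(S_m^2)_{11}}{(S_m)_{11}}\in[0,\|S_m\|].$$

Therefore, for $m<m'$,

$$\tau_m-\tau_{m'}=\frac1{N-m'}\sum_{i=m}^{m'-1}(\xi_i-\tau_m).\tag{3}$$

**Lemma 7.** *Let $S$ be a Haar conjugate of a positive definite $n\times n$ matrix. Let $\tau=\operatorname{tr}S$, and suppose $v=\operatorname{tr}S^2-\tau^2\le C$.*

1. *For $x>0$, $\ \mathbb P(|S_{11}-\tau|>x)\le2\exp\big(-cn\min\{x^2,x/\|S\|\}\big)+e^{-cn}$.*
2. *If $c\le\tau\le C$, then $\mathbb E\big|(S^2)_{11}/S_{11}-\tau-v/\tau\big|\le C\|S\|/\sqrt n$.*
3. *If $n\to\infty$, $\|S\|=o(\sqrt n)$ and $v\ge c$, then the leading $p\times p$ block $P$ satisfies $\sqrt{n/v}\,(P-\tau I)\Rightarrow G$.*

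*Proof.* Let $D$ be the diagonal form of $S$, and let $Z$ be an $n\times p$ standard Gaussian matrix over $\mathbb F$. In law,

$$P-\tau I=(Z^*Z)^{-1/2}\,Z^*(D-\tau)Z\,(Z^*Z)^{-1/2}.$$

The coefficients $D_{ii}-\tau$ sum to zero, have sum of squares $nv$, and are bounded by $\|S\|$. Lindeberg's theorem gives (3). Bernstein's inequality, applied with one column, gives (1).

For (2), the second moments of a uniform unit vector give

$$\operatorname{Var}S_{11}\le \frac{2v}n,\qquad\operatorname{Var}(S^2)_{11}\le\frac{2\operatorname{tr}S^4}n\le \frac{C\|S\|^2}n.$$

On $\{S_{11}\ge\tau/2\}$, the error in (2) is at most $C|(S^2)_{11}-\operatorname{tr}S^2|+C|S_{11}-\tau|$. The complement has probability $O(1/n)$, and the error there is $O(\|S\|)$. ∎

Put $h=(N-m_*)r^2\sigma^2\asymp1$. In each regime we prove (T) and the following statement.

**(S)** The variables $\Xi_N=\sigma^{-1}(\tau_{m_*}/r^2-1)$ are tight. For fixed $K$, uniformly over $|t_m|\le K$,

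$$\tau_m-r^2\to0\ \text{ and }\ v_m-r^2h\to0\ \text{ in probability},\qquad\mathbb E\big[|\xi_m-r^2-h|\,1_\Omega\big]\to0.$$

Here $\Omega$ is an event of probability tending to one, on which these $S_m$ have norm $o(\sqrt N)$.

### 3.2 The edge

Here $r^2=\tau_0$, $h=v_0/\tau_0$ and $\Xi_N=0$. The hypothesis makes $a^2$ uniformly integrable under the measures $\mu_N$. In particular $\|S_m\|\le\|A\|=o(\sqrt N)$.

For $j=1,2$, interlacing shows that $\operatorname{Tr}A^j-\operatorname{Tr}S_m^j$ lies between $0$ and the sum of the $m$ largest $a_i^j$. Thus $|\tau_m-\tau_0|+|v_m-v_0|$ is deterministically small when $m/N$ is small, uniformly in $N$. Together with Lemma 7(2), this proves (S).

It also gives $\delta\in(0,1/2)$ such that, for large $N$ and $i\le\delta N$,

$$\mathbb E\big[\min(\xi_i,r^2+h)\mid\mathcal F_i\big]\ge r^2+3h/4 .$$

By Azuma's inequality and (3), for $m\le\delta N$,

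$$\mathbb P\big(\tau_m>r^2-hm/(2N)\big)\le e^{-cm}.$$

Note that $hm/N=r^2\sigma t_m$. For $t_m\ge4K$, Lemma 7(1) therefore gives

$$\mathbb P\big(d_m\ge r^2(1-K\sigma)\big)\le Ce^{-cm}+2\exp\big(-c\min\{t_m^2,\ t_m\sqrt N/\|A\|\}\big).$$

For every $L$ this is $O(e^{-Lt_m})$. For $m>\delta N$, stochastic monotonicity gives the bound $O(e^{-L\delta t_m})$. Since $L$ is arbitrary, (T) follows.

### 3.3 The bulk

Choose $\delta>0$ with $[\alpha_0-\delta,\alpha_0+\delta]\subset(\mu\{0\},1)$. Write $n=N-m$, and let $\mathcal I$ be the set of $m$ with $|n/N-\alpha_0|\le\delta$. All estimates below are uniform in $m\in\mathcal I$.

Let $Z$ be an $N\times n$ standard Gaussian matrix with rows $\mathbf z_i$. Put

$$H=Z^*A^{-1}Z,\qquad H_i=H-\mathbf z_i^*\mathbf z_i/a_i .$$

Since $S_m^{-1}$ is a corner of $V^*A^{-1}V$, the matrix $S_m$ has the law of $(Z^*Z)^{1/2}H^{-1}(Z^*Z)^{1/2}$.

**Norm.** Choose $b$ with $\mu([0,b))>\alpha_0+\delta$. For large $N$, at least $n+cN$ of the $a_i$ are smaller than $b$. The corresponding rows of $Z$, even with one removed, form a Gaussian matrix with aspect ratio bounded away from one. The standard bounds on extreme singular values of Gaussian matrices give, with probability at least $1-Ce^{-cN}$,

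$$\max_i\|H_i^{-1}\|\le C/N,\qquad\|S_m\|\le C_0.\tag{4}$$

**Law of large numbers.** Put $q_i=\mathbf z_iH_i^{-1}\mathbf z_i^*$. The Sherman–Morrison formula gives $\mathbf z_iH^{-1}\mathbf z_i^*=a_iq_i/(a_i+q_i)$. Hence

$$n=\sum_i\frac{q_i}{a_i+q_i},\qquad\operatorname{Tr}S_m=\sum_i\frac{a_iq_i}{a_i+q_i}.\tag{5}$$

The matrix $H_i^{-1}-H^{-1}$ is nonnegative and has rank one, so its trace is at most $\|H_i^{-1}\|$. By (4) and Bernstein's inequality, $\max_i|q_i-\operatorname{Tr}H^{-1}|\to0$ in probability.

Suppose $n/N\to\alpha(\eta)$. The increasing functions $q\mapsto\int q(a+q)^{-1}d\mu_N$ converge pointwise to the strictly increasing function $\alpha$. The first identity in (5) therefore forces $\max_i|q_i-\eta|\to0$. The second then gives $\operatorname{Tr}S_m/N\to\eta(1-\alpha(\eta))$, because its summands are $1$-Lipschitz in $q_i$. Thus

$$\tau_m-\Psi(n/N)\to0\quad\text{in probability}.\tag{6}$$

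**Concentration.** We use the rank argument of [6]. The number of eigenvalues of $S_m$ above $x$ equals the number of positive eigenvalues of

$$Z^*Z-xH=\sum_i(1-x/a_i)\,\mathbf z_i^*\mathbf z_i .$$

Replacing one row changes this number by at most two. It therefore changes $\operatorname{tr}\min(S_m,C_0)^j$ by $O(1/N)$, for $j=1,2$. Define

$$\hat\tau_m=\mathbb E\operatorname{tr}\min(S_m,C_0),\qquad\hat v_m=\mathbb E\operatorname{tr}\min(S_m,C_0)^2-\hat\tau_m^2 .$$

The bounded differences inequality and (4) give

$$\mathbb P\big(|\tau_m-\hat\tau_m|+|v_m-\hat v_m|>x\big)\le Ce^{-cNx^2},\qquad0<x\le1.\tag{7}$$

By (6), $\hat\tau_m=\Psi(n/N)+o(1)$.

**Drift.** Take expectations in (3) with $m'=m+1$, on the event $\{\|S_m\|\le C_0\}$. By (4), (7) and Lemma 7(2),

$$N(\hat\tau_m-\hat\tau_{m+1})=w_m+o(1),\qquad w_m:=\frac{N\hat v_m}{n\hat\tau_m}.$$

Interlacing gives $|w_{m+1}-w_m|\le C/N$. Sum over $\varepsilon N$ consecutive indices, use $\hat\tau_m=\Psi(n/N)+o(1)$, and let $\varepsilon\to0$. This yields

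$$w_m=\Psi'(n/N)+o(1).\tag{8}$$

So the decrements of $\hat\tau_m$ lie between $c/N$ and $C/N$. Choose $m_*$ with $|\hat\tau_{m_*}-r^2|\le C/N$. Then $m_*/N\to1-\alpha_0$ and $h\to\alpha_0\Psi'(\alpha_0)$. Statement (S) follows from (4), (7), (8) and Lemma 7(2).

For $m\in\mathcal I$ with $m\ge m_*$, we have $\hat\tau_m\le r^2-c\sigma t_m+C/N$. The symmetric lower bound holds for $m\le m_*$. By (4), (7) and Lemma 7(1), the probabilities in (T) are at most $Ce^{-ct_m^2}$ for $m\in\mathcal I$. Stochastic monotonicity extends this to all $m$, with a smaller $c$. This proves (T).

### 3.4 Proof of (C)

Pass to a subsequence along which $\Xi_N\Rightarrow\Xi$. For bounded $t_m$, (3) and (S) give

$$\sigma^{-1}(\tau_m/r^2-1)=\Xi_N-t_m+o_{\mathbb P}(1).$$

In particular $\Xi_N$ is $\mathcal F_{m_1}$-measurable up to an error $o_{\mathbb P}(1)$.

By (S) and Lemma 7(3), the conditional law of $(P_{m_j}-\tau_{m_j}I)/(r^2\sigma)$ given $\mathcal F_{m_j}$ converges in probability to the law of $G$. For $j<k$, this variable is $\mathcal F_{m_{j+1}}$-measurable. Conditioning successively on $\mathcal F_{m_k},\dots,\mathcal F_{m_1}$ in the joint characteristic function proves (C). ∎

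We will use (T) through $D_m=(\det P_m)^{1/p}$, which equals $d_m$ or $\sqrt{d_md_{m+1}}$. For all $K,L$,

$$\mathbb P\big(|D_{m_j}/r^2-1|\le K\sigma\ \text{ for all }j\le k\big)\le Ce^{-L\max_j|t_{m_j}|}.\tag{9}$$

The limits found below do not depend on the subsequence in (C), so we no longer mention it. Put $T=\mathbb R$ in the bulk and $T=(0,\infty)$ at the edge.

## 4. Complex matrices, and real matrices at non-real points

Fix $F\in C_c(\mathbb C^k)$, viewed as a function of the local coordinates. Put

$$e_t(u)=(1+\sigma u)^{-t/\sigma}.$$

For $u$ in a compact set, $e_t(u)\to e^{-tu}$ and $|e_t(u)|^{\pm1}\le e^{C|t|}$.

**Complex matrices.** Write $B_{m_j}=z_0(1+\sigma u_j)$, and abbreviate $t_{m_j}$ to $t_j$. The weight in (1) is

$$W_{\mathbf m}=\big|\det\big(e_{t_j}(u_i)/e_{t_i}(u_i)\big)\big|^2.\tag{10}$$

We have $|B_{m_j}|^2=D_{m_j}$. Given $X$, the arguments of the $B_{m_j}$ are independent and uniform. On the support of $F$, each argument is confined to an interval of length $O(\sigma)$. Taking $L$ large in (9), we get

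$$\sigma^{-k}\,|\mathbb E\,FW_{\mathbf m}|\le Ce^{-\sum_j|t_j|}.\tag{11}$$

Write $D_{m_j}=r^2(1+2\sigma x_j)$ and $\arg B_{m_j}=\vartheta+\sigma y_j$. Then $u_j=x_j+iy_j+O(\sigma)$ on the support of $F$. Let $\varphi$ be the standard normal density. By (C),

$$\sigma^{-k}\,\mathbb E\,FW_{\mathbf m}\to\mathbb E\int F(u)\,\big|\det(e^{(t_i-t_j)u_i})\big|^2\prod_j\frac{\varphi(2x_j+t_j-\Xi)}\pi\,d^2u_j .$$

The sum in (1) is a Riemann sum of mesh $\sigma$. By (11) and dominated convergence, it tends to the integral of this limit over $t_1<\dots<t_k$ in $T$. In the bulk, a common shift of the $t_j$ removes $\Xi$. At the edge, $\Xi=0$.

Now $\varphi(2x+t)e^{2tx}=e^{-2x^2}\varphi(t)$. By Andréief's identity, the limiting correlation function is

$$\frac1{k!}\int_{T^k}\big|\det(e^{-t_ju_i})\big|^2\prod_j\frac{e^{-2x_j^2}\varphi(t_j)}\pi\,dt=\det\big(\mathcal K_T(u_i,u_j)\big),$$

where

$$\mathcal K_T(u,w)=\frac1\pi e^{-(\Re u)^2-(\Re w)^2}\int_Te^{-t(u+\bar w)}\varphi(t)\,dt .$$

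For $T=\mathbb R$ the integral equals $e^{(u+\bar w)^2/2}$. For $T=(0,\infty)$ it has the additional factor $\frac12\operatorname{erfc}((u+\bar w)/\sqrt2)$. So $\mathcal K_T$ is the Ginibre bulk or edge kernel multiplied by $e^{i\Re u\,\Im u-i\Re w\,\Im w}$. This factor cancels in determinants.

The limiting correlation functions are bounded by $\pi^{-k}$. They therefore determine the process, and convergence in law follows.

**Real matrices, $z_0\notin\mathbb R$.** Apply (2) to the pairs $\{\zeta_j,\bar\zeta_j\}$ with $\zeta_j=z_0(1+\sigma u_j)$. All signs equal $1$.

In the determinant, replace each pair of columns $(z^{1-m},z^{-m})$ by

$$\big((z-\bar z_0)z^{-m},\ (z-z_0)z^{-m}\big).$$

This multiplies the determinant by $(\bar z_0-z_0)^k$. The rows $\zeta_i$ now carry a factor $O(\sigma)$ in every second column, and the rows $\bar\zeta_i$ do so in every first column. To leading order the determinant therefore splits into two complex conjugate $k\times k$ determinants.

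The weight is unchanged by subtracting $m_*$ from all $m_j$ and dividing all $z_i$ by $r$. It follows that $W_{\mathbf m}$ equals the right side of (10) up to an error $O(\sigma e^{C\sum|t_j|})$.

It remains to find the law of $\zeta_j$. If $O_m$ is a reflection, then $B_m$ has negative determinant and does not contribute. If $O_m$ is the rotation by $\theta$, then $\operatorname{Tr}B_m=\cos\theta\,\operatorname{Tr}P_m^{1/2}$. Non-real eigenvalues thus have the form $D_m^{1/2}e^{\pm i\psi}$, where

$$\cos\psi=\omega\cos\theta,\qquad\omega=\frac{\operatorname{Tr}P_m^{1/2}}{2(\det P_m)^{1/4}}\ge1 .\tag{12}$$

Given $X$, the argument of the eigenvalue in the half-plane of $z_0$ has sub-probability density

$$\frac1{2\pi}\,\frac{|\sin\psi|}{\sqrt{\omega^2-\cos^2\psi}} .$$

This is at most $1/2\pi$. It tends to $1/2\pi$ uniformly near $\vartheta$ as $P_m/r^2\to I$. By (C), also

$$\sigma^{-1}(D_{m_j}/r^2-1)\Rightarrow\Xi-t_j+\operatorname{tr}G_j$$

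jointly in $j$. Hence the bound (11) and the limit of each term are the same as in the complex case, and so is the conclusion.

## 5. The real axis

Let $\mathbb F=\mathbb R$. Since $X$ and $-X$ have the same law, we may take $z_0=r$. From now on eigenvalues and the function $s$ are written in the coordinate $u$.

The argument uses only (2), (T) and (C). These also hold for the real Ginibre matrix, with $0<r\le1$, $\sigma=1/(r\sqrt N)$, $m_*=\lfloor N(1-r^2)\rfloor$ and $\Xi=0$. Indeed, in that case $Nd_m\sim\chi^2_{N-m}$, and the $NP_{m_j}$ are independent $2\times2$ Wishart matrices with $N-m_j$ degrees of freedom. So it suffices to show that the correlation measures have limits which depend only on $T$ and which determine a point process.

### Step 1. Signed correlations converge

Parametrize pairs by their sum and product. Call a function of $k$ pairs *admissible* if it is bounded, compactly supported and continuous almost everywhere. Let $\Lambda_N(F)$ be the left side of (2).

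We claim that for admissible $F$ there is a number $\Lambda(F)$, depending only on $F$ and $T$, such that

$$\Lambda_N(F)\to\Lambda(F),\qquad|\Lambda(F)|\le C^kk!\,\|F\|_\infty.\tag{13}$$

Here $C$ depends only on a bound $K$ for the points in the support of $F$.

A column operation gives

$$W_{\mathbf m}=\chi\,\frac{\det\big(u_ie_{t_j}(u_i),\ e_{t_j}(u_i)\big)}{\prod_j(u_{2j-1}-u_{2j})\,e_{t_j}(u_{2j-1})\,e_{t_j}(u_{2j})}.$$

Absorb each factor $u_{2j-1}-u_{2j}$ into a divided difference of two rows. This shows that, on the support of $F$,

$$|W_{\mathbf m}|\le(2k)!\prod_jCe^{C|t_j|}.\tag{14}$$

It also shows that $W_{\mathbf m}$ converges locally uniformly to the function $W_t$ obtained by replacing $e_t(u)$ with $e^{-tu}$.

Suppose both eigenvalues $z,z'$ of $B_m$ are $r+O(\sigma)$. Then $O_m$ is a rotation and, with $\omega$ as in (12),

$$\omega\cos\theta=\frac{z+z'}{2\sqrt{zz'}}=1+O(\sigma^2).$$

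Given $X$, this confines $\cos\theta$ to an interval of length $O(\sigma^2)$. That event has probability $O(\sigma)$, uniformly in $X$. Together with (9) and (14), this proves (11) in the present setting.

Put $Y_j=\sigma^{-1}(P_{m_j}/r^2-I)$, $\theta_j=\sigma y_j$ and $\mathsf J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For bounded $Y_j$ we have $\omega=1+O(\sigma^2)$, so only bounded $y_j$ contribute. Then

$$\sigma^{-1}(B_{m_j}/r-I)=y_j\mathsf J+Y_j/2+O(\sigma).$$

For fixed $t$, the function $Y\mapsto\sigma^{-k}\mathbb E[FW_{\mathbf m}\mid Y]$ is uniformly bounded. For almost every $Y$, it converges along every sequence tending to $Y$, by dominated convergence in the $y_j$. The limit law in (C) has a density, so the expectations converge. Summing over $\mathbf m$ and removing $\Xi$ as before, we obtain the limit

$$\Lambda(F)=\int_{\substack{t_1<\dots<t_k\\ t_j\in T}}dt\int_{\mathbb R^k}\frac{dy}{(4\pi)^k}\ \mathbb E\,(FW_t)\Big(\big(\operatorname{sp}[y_j\mathsf J+\tfrac12(G_j-t_jI)]\big)_{j\le k}\Big).\tag{15}$$

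The eigenvalues of $y\mathsf J+\frac12(G-tI)$ are

$$\frac{\operatorname{tr}G-t}2\pm\sqrt{q^2-y^2},\qquad q^2=\frac{(G_{11}-G_{22})^2}{16}+\frac{G_{12}^2}4.\tag{16}$$

If both have modulus at most $K$, then $|\operatorname{tr}G-t|\le2K$, and $y$ lies in a set of measure at most $3K$. By (14), $|\Lambda(F)|\le C^k\|F\|_\infty(2k)!/k!$. This completes the proof of (13).

### Step 2. Moment bounds

Let $n_c$ be the number of non-real pairs, and $n_r$ the number of real eigenvalues, in $\{|u|\le K\}$. If $F$ is the indicator that all $k$ pairs are non-real and lie in this disc, then $\Lambda_N(F)=k!\,\mathbb E\binom{n_c}k$.

The signs $s(x)$ of consecutive real eigenvalues alternate. So the even part of $\prod_{|x|\le K}(1+ws(x))$, as a polynomial in $w$, is $(1-w^2)^{\lfloor n_r/2\rfloor}$. If $F$ is the indicator that all pairs are real and lie in the disc, it follows that

$$\Lambda_N(F)=\frac{(2k)!}{2^k}\,\mathbb E\binom{\lfloor n_r/2\rfloor}k .$$

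By (13), both binomial moments have limits at most $C^k$. Hence all moments of local counts are bounded in $N$, and the counts of any subsequential limit have a finite exponential moment. Convergence of the correlation measures will therefore imply convergence in law.

### Step 3. A small average of signs

The use of $s$ as a spin variable is borrowed from Tribe and Zaboronski [28]. Put $\Gamma(b,b')=\mathbb E\,s(b)s(b')$. Summing over real eigenvalues,

$$\sum_{b<x\le b'}s(x)=\tfrac12\big(s(b')-s(b)\big).$$

For $b<b'<b''$, let $F$ be the indicator of real pairs with one point in $(b,b']$ and one in $(b',b'']$. Then

$$4\Lambda_N(F)=1+\Gamma(b,b'')-\Gamma(b,b')-\Gamma(b',b'').$$

For $k=1$ we have $W_t=1$. Let $b'\to-\infty$, and let both gaps tend to infinity. By (15), (16) and dominated convergence,

$$\Lambda(F)\to\mathbb E\int_{|y|<q}4\sqrt{q^2-y^2}\,\frac{dy}{4\pi}=\frac12\,\mathbb Eq^2=\frac14 .$$

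Fix $K$ and $\varepsilon\in(0,1)$, and let $Q=\lceil9/\varepsilon^3\rceil$. By the above, we can choose $b_0<b_1<\dots<b_Q<-K$, independently of the ensemble, such that for large $N$

$$|\Gamma(b_i,b_j)-\Gamma(b_0,b_j)+\Gamma(b_0,b_i)|\le\varepsilon,\qquad1\le i<j\le Q .$$

Now take any two sequences of ensembles that satisfy (2), (T) and (C) with the same $T$. Their dimensions may differ. By the pigeonhole principle in $[-1,1]^2$, there is a set $\mathcal A\subset\{1,\dots,Q\}$ with $|\mathcal A|\ge1/\varepsilon$ on which $\Gamma(b_0,b_i)$ varies by at most $\varepsilon$ for each of the two ensembles. The set may depend on $N$. For both ensembles,

$$\bar s=\frac1{|\mathcal A|}\sum_{i\in\mathcal A}s(b_i)\qquad\text{satisfies}\qquad\mathbb E\,\bar s^{\,2}\le3\varepsilon.\tag{17}$$

### Step 4. Removing the signs

Each expectation in Theorem 1 is a finite sum of quantities

$$M_N(F)=\mathbb E\sum F(x_1,\dots,x_\ell;w_1,\dots,w_{\ell'}).$$

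Here $x_1<\dots<x_\ell$ are real eigenvalues, the $w_i$ are distinct eigenvalues in the upper half-plane, and $F$ is continuous and vanishes unless all points have modulus at most $K$. If $\ell=0$, then $M_N(F)$ is a signed correlation and Step 1 applies. Assume $\ell\ge1$.

Take $x_0=b<-K$ and put $s_i=s(x_i)$. The sum of $s(y)$ over real eigenvalues $y\in(x_{i-1},x_i)$ equals $-(s_i+s_{i-1})/2$. For $J\subset\{1,\dots,\ell\}$ with $|J|\equiv\ell\pmod 2$, it follows that

$$\mathbb E\sum F\,\prod_{i=1}^\ell s_i\prod_{i\in J}(s_i+s_{i-1})=\Lambda_N(F_{J,b})\tag{18}$$

for an admissible $F_{J,b}$ that does not depend on the ensemble. Indeed, the left side is a constant times a sum over an even number $\ell+|J|$ of real eigenvalues, each weighted by its sign. We group these into consecutive pairs.

Temporarily replace $s_0$ by $0$. Expand $\prod_{i\in J}(s_i+s_{i-1})$, using $s_i^2=1$. The result is $\prod_{i\in J}s_i$ plus monomials whose degree has the same parity and whose indices have a smaller sum. By induction on that sum, there are constants $c_J$ such that

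$$\prod_{i=1}^\ell s_i=\sum_{|J|\equiv\ell}c_J\prod_{i\in J}(s_i+s_{i-1})\Big|_{s_0=0}\qquad\text{on }\{\pm1\}^\ell .$$

Each product is affine in $s_0$. Averaging (18) over $b=b_i$, $i\in\mathcal A$, therefore replaces $s_0$ by $\bar s$. By (17), Step 2 and Cauchy–Schwarz,

$$\Big|M_N(F)-\frac1{|\mathcal A|}\sum_{i\in\mathcal A}\sum_Jc_J\Lambda_N(F_{J,b_i})\Big|\le C_F\,\mathbb E\big[|\bar s|\,(n_r+n_c)^{\ell+\ell'}\big]\le C_F'\sqrt\varepsilon .$$

The constant $C_F'$ does not depend on $\varepsilon$. The finitely many numbers $\Lambda_N(F_{J,b_i})$ have the same limits for the two sequences of ensembles. Since $\varepsilon$ is arbitrary, the difference between their values of $M_N(F)$ tends to zero.

This applies to any two subsequences, of our ensemble or of the Ginibre ensemble. So $M_N(F)$ converges, with the same limit as for the real Ginibre ensemble. Together with Step 2, this completes the proof of Theorem 1. ∎

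## 6. The spectral radius

By Proposition 4(a), $\max_j|\lambda_j|^2$ has the law of $\max_md_m$. Write the square of the threshold in Theorem 2 as $\ell=r^2(1+\sigma y)$. Then $y^2=\gamma+2x+o(1)$. Put

$$q_m=\mathbb P(d_m>\ell\mid\mathcal F_m).$$

We claim that

$$\max_mq_m\to0,\qquad\sum_mq_m\to e^{-x}\qquad\text{in probability}.\tag{19}$$

Let $M=\sigma^{-1}\log N$. By (T) with $L=2$, $\ \mathbb E\sum_{m>M}q_m\to0$.

Since $A$ is bounded, interlacing gives $|\tau_m-\tau_0|+|v_m-v_0|\le CM/N$ for $m\le M$. Lemma 7(2) then gives $\mathbb E|\xi_m-r^2-h|\le CM/N$. By (3),

$$\mathbb E\max_{m\le M}\big|\tau_m-r^2(1-\sigma t_m)\big|\le CM^2/N^2.\tag{20}$$

Let $\nu_1,\dots,\nu_n$ be the eigenvalues of $S_m$, and let $E_i$ be independent standard exponential variables. Given $\mathcal F_m$, the pivot $d_m$ has the law of $\sum\nu_iE_i/\sum E_i$. So $q_m$ is the conditional probability that

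$$\sum_i(\nu_i-\ell)(E_i-1)>n(\ell-\tau_m).$$

By (20), with probability tending to one, the standardized threshold satisfies

$$\zeta_m=\frac{\sqrt n\,(\ell-\tau_m)}{\sqrt{v_m+(\ell-\tau_m)^2}}=y+t_m+O(N^{-1/3})\qquad\text{for all }m\le M .$$

We apply the Cramér–Petrov moderate deviation theorem [24, Ch. VIII]. For $n$ independent centred variables with a uniformly bounded exponential moment and total variance at least $cn$, it says that the standardized sum exceeds $\zeta$ with probability $(1+o(1))\bar\Phi(\zeta)$, uniformly for $0\le\zeta=o(n^{1/6})$. Here $\bar\Phi$ is the Gaussian tail.

Thus $q_m=(1+o(1))\bar\Phi(y+t_m)$ uniformly in $m\le M$, with probability tending to one. On that event,

$$\sum_{m\le M}q_m\sim\frac1\sigma\int_0^\infty\bar\Phi(y+t)\,dt\sim\frac{\varphi(y)}{\sigma y^2}\to e^{-x},$$

because $e^{-\gamma/2}=\sqrt{2\pi}\,\sigma\log\sigma^{-2}$ and $y^2\sim\log\sigma^{-2}$. This proves (19).

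We finish with Freedman's method for dependent rare events [13]. The products

$$\prod_{i<m}\frac{1_{\{d_i\le\ell\}}}{1-q_i}$$

form a martingale of mean one, once we stop at the first $m$ for which $q_m>1/2$ or $\sum_{i\le m}q_i>e^{-x}+1$. The stopped martingale is uniformly bounded. By (19), its final value is

$$e^{e^{-x}}\,1_{\{\max_md_m\le\ell\}}+o_{\mathbb P}(1).$$

Taking expectations proves Theorem 2. ∎
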